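\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\muu}{\widehat{\mu}}
\newcommand{\D}{\mathcal{D}(\Omega)}
\newcommand{\A}{\mathcal{A}(\Omega)}
\newcommand{\s}{\mathcal{S}(\Omega)}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[A sharp product inequality for Neumann eigenvalues]{A Sharp Product Inequality for Neumann Eigenvalues and Stability of the Reciprocal Sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that balls are the unique maximizers of the product of the first $d$ nonzero Neumann eigenvalues among bounded Lipschitz domains of given volume in $\R^d$, for every $d\geq2$. This strengthens the reciprocal-sum inequality of He, Li, and Tang, and in the plane it confirms a conjecture of Polterovich. As a consequence, the spectral and geometric stability estimates of Li and Wang hold with explicit constants of optimal order in the dimension, and we obtain the best constant in their planar estimate for the eigenvalue sum. We also show that the ball maximizes the power means of these eigenvalues up to a critical exponent of exact order $1/d$. The proofs combine anisotropic trial functions with repeated folding across hyperplanes.
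\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Throughout the paper, $d\geq2$ and $\Omega\subset\R^d$ is a bounded Lipschitz domain with Neumann eigenvalues
\[
0=\mu_0(\Omega)<\mu_1(\Omega)\leq\mu_2(\Omega)\leq\cdots.
\]
We write $\B$ for the unit ball, $\omega_d$ for its volume, and
\[
\lambda=\mu_1(\B)=\dots=\mu_d(\B),\qquad \muu_i(\Omega)=\left(\frac{|\Omega|}{\omega_d}\right)^{2/d}\mu_i(\Omega).
\]
One has $d+1<\lambda<d+\frac32$; see Lemma~\ref{lem:profile}.

The inequality of Szeg\H{o} \cite{Sze54} and Weinberger \cite{Wei56} states that $\muu_1(\Omega)\leq\lambda$, with equality only for balls. Ashbaugh and Benguria \cite{AB93} conjectured the same bound for the harmonic mean of $\muu_1,\dots,\muu_d$, that is,
\[
\D:=\sum_{i=1}^d\frac1{\muu_i(\Omega)}-\frac d\lambda\geq0 .
\]
After Wang and Xia \cite{WX} had treated $d-1$ terms, the conjecture was proved by He, Li, and Tang \cite{HLT26}. Li and Wang then made it quantitative. Put $\s=\sum_{i=1}^d\muu_i(\Omega)$, and let $\A$ be the Fraenkel asymmetry, the infimum of $|\Omega\triangle B|/|\Omega|$ over balls $B$ of volume $|\Omega|$.

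\begin{theorem}[{\cite{LW26}}]\label{thm:LW}
There are positive constants $\gamma_d,\tau_d,\kappa_d$ such that every $\Omega$ satisfies
\[
\D\geq\gamma_d\max_{1\leq i\leq d}\big(\muu_i(\Omega)-\lambda\big)^2,\qquad
\D\geq\tau_d\,|\s-d\lambda|,\qquad
\D\geq\kappa_d\,\A^2 .
\]
\end{theorem}

The exponents here are optimal, but the constants obtained in \cite{LW26} are small. As $d\to\infty$ they have orders $d^{-6}$, $d^{-5}$ and $d^{-2}$, and in the plane $\gamma_2\approx1.9\times10^{-4}$ and $\tau_2\approx9.8\times10^{-4}$.

A much stronger remainder would follow if the harmonic mean could be replaced by the geometric mean. In the plane this is Polterovich's conjecture that the disk maximizes $\mu_1\mu_2$ at given area. It is recorded in the seminar abstract \cite{Ena09}, which announces the simply connected case; we know of no published proof of that announcement. Enache and Philippin \cite{EP13} gave product bounds for polygons, and Dai and Sun \cite{DS26} recently proved the analogous conjecture of Laugesen and Siudeja \cite{LS09} for triangles. For the product of Steklov eigenvalues, see \cite{ZTL26}. In this paper we prove the Neumann product inequality for all domains and in all dimensions, and deduce stability from it.

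\subsection{Main results}
Our main theorem is the following.

\begin{theorem}\label{thm:product}
For every bounded Lipschitz domain $\Omega\subset\R^d$,
\begin{equation}\label{eq:product}
\muu_1(\Omega)\,\muu_2(\Omega)\cdots\muu_d(\Omega)\leq\lambda^d,
\end{equation}
with equality if and only if $\Omega$ is a ball. Moreover,
\begin{equation}\label{eq:truncated}
\prod_{i=1}^d\max\left\{\muu_i(\Omega),\tfrac14\muu_d(\Omega)\right\}\leq\lambda^d .
\end{equation}
\end{theorem}

Inequality \eqref{eq:product} is equivalent to the stability estimate
\begin{equation}\label{eq:psi}
\D\geq\frac1\lambda\sum_{i=1}^d\psi\left(\frac{\muu_i(\Omega)}{\lambda}\right),\qquad \psi(y)=\frac1y-1+\log y\geq0 .
\end{equation}
The refinement \eqref{eq:truncated} gives $\muu_d(\Omega)\leq4^{1-1/d}\lambda$, and it also contains the Bucur--Henrot inequality $\muu_2(\Omega)\leq2^{2/d}\lambda$ of \cite{BH19}. We obtain the following improvement of Theorem~\ref{thm:LW}.

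\begin{theorem}\label{thm:stability}
For every bounded Lipschitz domain $\Omega\subset\R^d$,
\begin{align}
\D&\geq\frac1{15\lambda^3}\sum_{i=1}^d\big(\muu_i(\Omega)-\lambda\big)^2,\label{eq:stab1}\\
\D&\geq\frac1{4\lambda^2}\,|\s-d\lambda|,\label{eq:stab2}\\
\D&\geq\frac1{64\lambda}\,\A^2.\label{eq:stab3}
\end{align}
For $d=2$, Theorem~\ref{thm:LW} holds with $\gamma_2=\frac1{2\lambda^3}\approx0.0128$ and $\tau_2=\frac1{\lambda^2}\approx0.0870$.
\end{theorem}

Li and Wang also bounded the gaps in the first cluster by $\lambda-\muu_1(\Omega)$. Their coefficient for $\muu_d-\muu_1$ is about $3.544$ when $d=2$, and has order $d^2$ for large $d$. The next result lowers these to $3$ and to order $d$.

\begin{corollary}\label{cor:gap}
For $2\leq j\leq d$,
\begin{equation}\label{eq:gap}
\muu_j(\Omega)-\muu_1(\Omega)\leq\frac{3}{4^{(d-j+1)/d}-1}\,\big(\lambda-\muu_1(\Omega)\big).
\end{equation}
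\end{corollary}

The method applies to any $d$ consecutive eigenvalues.

\begin{theorem}\label{thm:shift}
For every integer $n\geq0$,
\[
\prod_{i=1}^d\max\left\{\muu_{n+i}(\Omega),\tfrac14\muu_{n+d}(\Omega)\right\}\leq4^n\lambda^d .
\]
\end{theorem}

In particular $\muu_2\cdots\muu_{d+1}\leq4\lambda^d$, which is the value for two disjoint equal balls. This upgrades the Euclidean case of the harmonic-mean inequality of Chen and Yang \cite{CY26} to the geometric mean.

It is natural to ask how far the mean can be raised. Let
\[
\mathcal M_p(\Omega)=\Big(\frac1d\sum_{i=1}^d\muu_i(\Omega)^p\Big)^{1/p},
\]
with $\mathcal M_0$ the geometric mean. The ball need not maximize $\mathcal M_1$; see \cite[Section 5]{HLT26}.

\begin{theorem}\label{thm:power}
There is an absolute constant $c>0$ such that $\mathcal M_p(\Omega)\leq\lambda$ for all $d\geq2$ and $p\leq c/d$, with equality if and only if $\Omega$ is a ball.
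\end{theorem}

The dependence on the dimension is optimal in the following sense.

\begin{theorem}\label{thm:sharp}
\leavevmode
\begin{enumerate}
\item[(i)] As $d\to\infty$, the best constants $\gamma_d,\tau_d,\kappa_d$ in Theorem~\ref{thm:LW} have exact orders $d^{-3},d^{-2},d^{-1}$, and the best coefficient in \eqref{eq:gap} for $j=d$ has exact order $d$. The best constant $\tau_2$ is $\lambda^{-2}$.
\item[(ii)] The right-hand side of \eqref{eq:psi} cannot be multiplied by a factor larger than $1$ that is independent of $d$.
\item[(iii)] There is an absolute constant $C$ such that, for all large $d$ and all $p\geq C/d$, some ellipsoid has $\mathcal M_p>\lambda$.
\end{enumerate}
\end{theorem}

Thus the ball maximizes $\mathcal M_p$ in every dimension if and only if $p\leq0$. Apart from $\tau_2$, we do not determine the best stability constants, or the critical exponent, in a fixed dimension.

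\subsection{Proof strategy}
The proofs in \cite{HLT26,LW26} use Weinberger's trial functions, which are the same for every domain. Ours depend on the eigenvalues to be estimated. Given positive numbers $m_1,\dots,m_d$, we build a vector field $U$ for which $\sum_i(|\nabla U_i|^2-m_iU_i^2)$ has a majorant adapted to the ellipsoid $\{\sum_i m_ix_i^2\leq\lambda\}$. Weinberger's mass transplantation then compares $|\Omega|$ with the volume of this ellipsoid, which depends only on $\prod_im_i$. Affine images of the eigenfunctions of the ball lose a term of second order, as Dai and Sun \cite{DS26} observed for triangles. We correct their squares by factors that are affine in $x_1^2,\dots,x_d^2$, with a skew-symmetric structure. By convexity, the required pointwise inequality reduces to twenty-four rational numbers, the same in every dimension.

This construction works when the ratios $m_i/m_j$ are at most $4$. To remove the restriction, we fold $\Omega$ once for each eigenvalue below $\mu_d/4$. Each fold costs a factor $4$ in the product and lets us replace one such eigenvalue by $\mu_d$. A single fold is the device of \cite{GNP09,BH19,FL22}; rotating the frame to gain orthogonality appears in \cite{AB93,WX}; and the two are combined in \cite{BMN}. We handle any number of folds by a parity argument of the kind used for Borsuk--Ulam theorems on Stiefel manifolds \cite{CCFH20}.

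\subsection{Organization of the paper}
Section~\ref{sec:prelim} contains the facts needed about the ball and the folding lemma. The trial functions are constructed in Section~\ref{sec:trial}. Theorems~\ref{thm:product}, \ref{thm:shift} and \ref{thm:power} are proved in Section~\ref{sec:product}, Theorem~\ref{thm:stability} and Corollary~\ref{cor:gap} in Section~\ref{sec:stability}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

\section{Preliminaries}\label{sec:prelim}

From now on we normalize $|\Omega|=\omega_d$ and write $\mu_i=\mu_i(\Omega)=\muu_i(\Omega)$.

\subsection{The radial profile}
Let $j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_{d/2}$. It is classical that $\lambda<j_1^2$ and that the eigenspace of $\B$ for $\lambda$ is spanned by the functions $x_i\phi(|x|^2)$, where
\[
\phi(T)=\prod_{n\geq1}\Big(1-\frac{\lambda T}{j_n^2}\Big).
\]
This product representation is also used in \cite[Section 4]{LW26}. The eigenvalue equation and the boundary condition read
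\begin{equation}\label{eq:ode}
4T\phi''+2(d+2)\phi'+\lambda\phi=0,\qquad \phi(1)+2\phi'(1)=0 .
\end{equation}
On $[0,1]$ set $\Phi=\phi^2$ and $\ell=-\Phi'/\Phi$.

\begin{lemma}\label{lem:profile}
We have $d+1<\lambda<d+\frac32$ and $j_1^2>2(d+2)$. For $0\leq T\leq1$,
\[
1\leq\frac1{\ell(T)}\leq1+\frac{1-T}4,\qquad T\Phi(T)\leq\Phi(1)\leq\Phi(T).
\]
\end{lemma}

\begin{proof}
With $\ell_n=2\lambda/(j_n^2-\lambda T)>0$ we have
\[
\ell=\sum_n\ell_n,\qquad \ell'=\frac12\sum_n\ell_n^2,\qquad \ell''=\frac12\sum_n\ell_n^3 .
\]
These are positive, and $2\ell'^2\leq\ell\ell''$ by the Cauchy--Schwarz inequality. Hence $1/\ell$ is decreasing and concave. By \eqref{eq:ode},
\[
2T\ell'=T\ell^2-(d+2)\ell+\lambda,\qquad \ell(1)=1 .
\]
At $T=0$ this gives $\lambda/(d+2)=\ell(0)>2\lambda/j_1^2$. At $T=1$, the equation and its derivative give
\[
2\ell'(1)=\lambda-d-1,\qquad 2\ell''(1)=1-(d+2)\ell'(1).
\]
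Therefore $0<\ell'(1)<\frac1{d+2}\leq\frac14$, which proves the bounds on $\lambda$. The bounds on $1/\ell$ follow from monotonicity and from the tangent line at $T=1$. Finally, $\Phi'<0$ and $(T\Phi)'=(1-T\ell)\Phi\geq0$.
\end{proof}

\subsection{Repeated folding}
Call $\F:\R^d\to\R^d$ a \emph{$k$-folding} if $\R^d$ is covered by at most $2^k$ closed convex polyhedra on each of which $\F$ is an isometry. Such a map is $1$-Lipschitz. For Lipschitz $v$ and measurable $W\geq0$ it satisfies
\begin{equation}\label{eq:fold}
|\nabla(v\circ\F)|=|\nabla v|\circ\F\quad\text{a.e.},\qquad \int_\Omega W\circ\F\dd x\leq2^k\int_{\R^d}W\dd x .
\end{equation}
Call a bounded Lipschitz field $U:\R^d\to\R^d$ \emph{admissible} if each $U_i$ is odd in $x_i$ and even in the other variables, and $U(x)\cdot x\to+\infty$ as $|x|\to\infty$. Let $\varphi_0=1,\varphi_1,\dots$ be an orthogonal basis of real eigenfunctions corresponding to $\mu_0,\mu_1,\dots$.

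\begin{lemma}\label{lem:fold}
For every admissible $U$ and every $k\geq0$, there is a $k$-folding $\F$ such that
\begin{equation}\label{eq:orth}
\int_\Omega (U_i\circ\F)\,\varphi_j\dd x=0\qquad(1\leq i\leq d,\quad 0\leq j\leq k+i-1).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: one fold.} Regard $\R^{n-1}$ as $e_n^\perp\subset\R^n$. A unit vector $\xi\neq\pm e_n$ in $\R^n$ can be written uniquely as $\xi=\sin\vartheta\,\nu+\cos\vartheta\,e_n$, with $0<\vartheta<\pi$ and $\nu\in\R^{n-1}$ a unit vector. Define $f_\xi:\R^{n-1}\to\xi^\perp$ by
\[
f_\xi(x)=x-(x\cdot\nu)\nu+\big(|\cot\vartheta|-|x\cdot\nu-\cot\vartheta|\big)(\cos\vartheta\,\nu-\sin\vartheta\,e_n),
\]
and put $f_{\pm e_n}(x)=x$. The map $f_\xi$ fixes $0$ and is an isometry on each side of the hyperplane $x\cdot\nu=\cot\vartheta$. Moreover, $f_\xi(x)-x$ lies in the span of $\xi$ and $e_n$.

Replacing $(\nu,\vartheta)$ by $(-\nu,\pi-\vartheta)$ shows that $f_{-\xi}=f_\xi$. If $\cot\vartheta\geq|x|$, then
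\[
f_\xi(x)=x+(x\cdot\nu)\big((\cos\vartheta-1)\nu-\sin\vartheta\,e_n\big).
\]
Hence $f_\xi(x)$ is jointly continuous in $(\xi,x)$, also at $\xi=\pm e_n$.

\emph{Step 2: the parameter space.} Let $Y$ be the set of orthonormal bases $(\xi_1,\dots,\xi_k,\eta_1,\dots,\eta_d)$ of $\R^{d+k}$ with $\xi_j\in\R^{d+j}$ for every $j$. Given its predecessors, $\xi_j$ ranges over a $d$-dimensional sphere. Thus $Y$ is a closed manifold of dimension $kd+d(d-1)/2$. By Step~1 and induction, $f=f_{\xi_k}\circ\dots\circ f_{\xi_1}$ maps $\R^d$ into $\{\xi_1,\dots,\xi_k\}^\perp$, which is spanned by the $\eta_i$. (For $k=0$, $f$ is the identity.) Consequently, for $z\in\R^d$,
\[
\F(x)=\big(\eta_i\cdot f(x)+z_i\big)_{i=1}^d
\]
is a $k$-folding with $|\F(x)-z|\leq|x|$.

Let $\Psi_{ij}$ denote the integrals in \eqref{eq:orth}. They are continuous functions on $Y\times\R^d$, and their number $\sum_i(k+i)$ equals $\dim Y+d$. Since
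\[
U(\F(x))\cdot z\geq U(\F(x))\cdot\F(x)-\|U\|_\infty|x|,
\]
we can fix $L$ so large that
\begin{equation}\label{eq:outward}
\sum_iz_i\Psi_{i0}>0\qquad\text{whenever }|z|=L .
\end{equation}

The group $\Gamma=\{\pm1\}^{k+d}$ acts freely on $Y\times\{|z|\leq L\}$, each generator changing the sign of one $\xi_j$ or of one pair $(\eta_i,z_i)$. The function $\Psi_{ij}$ is odd in $(\eta_i,z_i)$ and invariant under the other generators. So $\Psi$ defines a section of a vector bundle of rank $\dim X$ over the compact manifold with boundary $X=(Y\times\{|z|\leq L\})/\Gamma$.

\emph{Step 3: parity.} Put $(\epsilon_1,\dots,\epsilon_{k+d})=(e_{d+1},\dots,e_{d+k},e_1,\dots,e_d)$. The formulas
\[
\Psi^0_{i0}=z_i,\qquad \Psi^0_{ij}=\eta_i\cdot\epsilon_j\quad(1\leq j\leq k+i-1)
\]
define a smooth section of the same bundle, which also satisfies \eqref{eq:outward}. At a zero of $\Psi^0$ we find successively $z=0$, then $\eta_i=\pm e_i$ for $i=d,\dots,1$, and then $\xi_j=\pm e_{d+j}$ for $j=1,\dots,k$. Thus $\Psi^0$ has exactly one zero in $X$.

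This zero is nondegenerate. Indeed, tangent vectors to $Y$ there have the form $\dot\xi_j=Se_{d+j}$, $\dot\eta_i=Se_i$, where $S$ is skew-symmetric and its lower right $k\times k$ block vanishes. The differential of $\Psi^0$ lists $\dot z$ and all the independent entries of $S$.

By \eqref{eq:outward}, the linear homotopy from $\Psi^0$ to $\Psi$ has no zero on $\partial X$. The parity of the number of zeros of a transverse section is invariant under such homotopies. If $\Psi$ had no zero, neither would a close smooth approximation of it, and we would reach a contradiction.
\end{proof}

\section{Anisotropic trial functions}\label{sec:trial}

For $m=(m_1,\dots,m_d)\in(0,\infty)^d$ and $x\in\R^d$, set
\begin{equation}\label{eq:notation}
A_i=\frac\lambda{m_i},\qquad t_i=\frac{x_i^2}{A_i},\qquad T=\sum_it_i,\qquad Q=\sum_{i<j}t_it_j\log^2\frac{m_i}{m_j}.
\end{equation}
The ellipsoid $E=\{T\leq1\}$ has volume $\omega_d\prod_i(\lambda/m_i)^{1/2}$.

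\begin{proposition}\label{prop:trial}
There is an absolute constant $R\in(4,5)$ with the following property. If $\max_im_i\leq R\min_im_i$, then there are an admissible field $U$ and a function $W$, vanishing outside $E$, such that
\begin{gather}
\sum_{i=1}^d\big(|\nabla U_i|^2-m_iU_i^2\big)\leq W-1-\frac{Q}{800}\,1_E\qquad\text{a.e. in }\R^d,\label{eq:pointwise}\\
\int_EW\dd x=|E|,\qquad W\geq\frac d{10}(1-T)\quad\text{on }E.\label{eq:W}
\end{gather}
\end{proposition}

\subsection{An elementary inequality}
For $N>7$ and $b,b'\in[0,1]$, put
\[
a(b)=\frac{4+5b}{N-7b},\qquad \alpha(b,b')=\frac{(4+5b)(N-7b')}{5N+28}.
\]
The function $a$ is increasing, and
\begin{equation}\label{eq:alpha}
(b-b')\,a(b)=\big(a(b)-a(b')\big)\,\alpha(b,b').
\end{equation}
Consider parameters satisfying
\begin{equation}\label{eq:polytope}
\frac49\leq\rho\leq1,\qquad 0\leq\beta\leq T\leq1,\qquad 1\leq h\leq1+\frac{1-T}4 .
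\end{equation}
Set
\[
P(b)=1+\rho+(T-\rho)b-\beta,\qquad \sigma=2h-\frac{T-\rho}2 .
\]
Since $P(0)\geq\rho$ and $P(1)\geq1$, we have $P\geq\frac49$ on $[0,1]$. Define
\[
H(b,b')=\frac{P(b)+P(b')}2-\sigma\big(\alpha(b,b')+\alpha(b',b)\big)+h^2\left(\frac{\alpha(b,b')^2}{P(b)}+\frac{\alpha(b',b)^2}{P(b')}\right).
\]

\begin{lemma}\label{lem:H}
One can choose $N$ so that $R:=a(1)/a(0)\in(4,5)$ and $H(b,b')\leq-\frac1{100}$ for all $b,b'\in[0,1]$ and all parameters satisfying \eqref{eq:polytope}.
\end{lemma}

\begin{proof}
The function $(u,v)\mapsto u^2/v$ is convex for $v>0$. Hence $H$ is convex in $b$, convex in $b'$, and convex in $(\rho,T,\beta,h)$, in each case with the other variables fixed. Its maximum is therefore attained with $b,b'\in\{0,1\}$ at a vertex of the polytope \eqref{eq:polytope}. This polytope is the product of an interval and a tetrahedron, so it has eight vertices.

Take first $N=16$. Then $\alpha(0,0)=\frac{16}{27}$, $\alpha(1,1)=\frac34$, $\alpha(1,0)=\frac43$ and $\alpha(0,1)=\frac13$, so that
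\begin{gather*}
H(0,0)=P(0)-\frac{32}{27}\sigma+\frac{512\,h^2}{729\,P(0)},\qquad
H(1,1)=P(1)-\frac32\sigma+\frac{9h^2}{8P(1)},\\
H(1,0)=H(0,1)=\frac{P(0)+P(1)}2-\frac53\sigma+\frac{h^2}9\left(\frac{16}{P(1)}+\frac1{P(0)}\right).
\end{gather*}
The table lists these rational numbers at the vertices, rounded upward.
\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{cc|ccc|ccc}
\rho&(T,\beta,h)&P(0)&P(1)&\sigma&H(0,0)&H(1,1)&H(1,0)\\\hline
4/9&(0,0,1)&13/9&1&20/9&-0.703&-1.208&-0.626\\
4/9&(0,0,5/4)&13/9&1&49/18&-1.022&-1.325&-0.416\\
4/9&(1,0,1)&13/9&2&31/18&-0.110&-0.020&-0.182\\
4/9&(1,1,1)&4/9&1&31/18&-0.016&-0.458&-0.120\\
1&(0,0,1)&2&1&5/2&-0.611&-1.625&-0.833\\
1&(0,0,5/4)&2&1&3&-1.006&-1.742&-0.635\\
1&(1,0,1)&2&2&2&-0.019&-0.437&-0.388\\
1&(1,1,1)&1&1&2&-0.668&-0.875&-0.444
\end{array}
\]
The largest is $-\frac4{243}$. By continuity, all twenty-four remain below $-\frac1{100}$ when $N$ is slightly smaller than $16$. For such $N$, the ratio $a(1)/a(0)=\frac{9N}{4(N-7)}$ is slightly larger than $4$.
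\end{proof}

We fix these $N$ and $R$. The strict inequality $R>4$ will be used only for Theorem~\ref{thm:power} and the equality case in \eqref{eq:product}.

\subsection{Proof of Proposition~\ref{prop:trial}}
\emph{Step 1: the field on $E$.} Choose $b_i\in[0,1]$ with $a(b_i)/a(0)=A_i/\min_jA_j$. For $x\in E$, put
\[
\rho=\frac d{\lambda+1},\qquad \beta=\sum_jb_jt_j,\qquad h=\frac1{\ell(T)}.
\]
By Lemma~\ref{lem:profile}, $\frac49<\rho<\frac d{d+2}$ and \eqref{eq:polytope} holds. Let
\[
P_i=P(b_i)=w_i+\sum_j(b_i-b_j)t_j,\qquad w_i=1+\rho(1-b_i),
\]
and define
\[
u_i(x)=x_i\sqrt{\Phi(T)P_i}.
\]
These functions are smooth in a neighborhood of $E$. Write $\bar w=\frac1d\sum_iw_i$ and $w\cdot t=\sum_iw_it_i$. The matrix $b_i-b_j=(w_j-w_i)/\rho$ is skew-symmetric, and $d/\rho=\lambda+1$. Therefore
\begin{equation}\label{eq:sums}
\sum_it_iP_i=w\cdot t,\qquad \sum_iP_i=d\bar w+(\lambda+1)(w\cdot t-\bar wT).
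\end{equation}

\emph{Step 2: the pointwise estimate.} Since $\partial_{t_j}(\Phi P_i)=-\Phi\,(\ell P_i-b_i+b_j)$, we have
\[
|\nabla u_i|^2-m_iu_i^2=\Phi\left[P_i-(\lambda+2\ell)t_iP_i+\sum_jt_it_j\frac{A_i}{A_j}\frac{(\ell P_i-b_i+b_j)^2}{P_i}\right].
\]
Sum over $i$, add and subtract $\ell^2\sum_{i,j}t_it_jP_i=\ell^2T\,w\cdot t$ inside the bracket, and use \eqref{eq:sums}. This gives
\begin{equation}\label{eq:F}
F:=\sum_i\big(|\nabla u_i|^2-m_iu_i^2\big)=G+\Phi\ell^2\sum_{i<j}t_it_j\mathcal E_{ij},
\end{equation}
where
\[
G=\Phi\Big[\bar w\big(d-(\lambda+1)T\big)+(1-2\ell+\ell^2T)\,w\cdot t\Big]
\]
and, with $K=b_i-b_j$,
\[
\mathcal E_{ij}=\frac{A_i}{A_j}\frac{(P_i-hK)^2}{P_i}+\frac{A_j}{A_i}\frac{(P_j+hK)^2}{P_j}-P_i-P_j .
\]
Expanding the squares,
\[
A_iA_j\mathcal E_{ij}=(A_i-A_j)(A_iP_i-A_jP_j)-2hK(A_i^2-A_j^2)+h^2K^2\Big(\frac{A_i^2}{P_i}+\frac{A_j^2}{P_j}\Big).
\]
Because $P_i-P_j=(T-\rho)K$,
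\[
A_iP_i-A_jP_j=(A_i-A_j)\frac{P_i+P_j}2+\frac{T-\rho}2K(A_i+A_j).
\]
By \eqref{eq:alpha}, $KA_i=(A_i-A_j)\alpha(b_i,b_j)$ and $KA_j=(A_i-A_j)\alpha(b_j,b_i)$. Substituting these identities and applying Lemma~\ref{lem:H}, we find
\[
\mathcal E_{ij}=\frac{(A_i-A_j)^2}{A_iA_j}\,H(b_i,b_j)\leq-\frac1{100}\log^2\frac{m_i}{m_j},
\]
where we also used $(q-1)^2/q\geq\log^2q$ for $q>0$.

Set $C_0=(\lambda+1-d)\bar w\,\Phi(1)$, so that $0<C_0\leq\frac52\bar w\,\Phi(1)\leq5\Phi(1)$. Define $W=1+G/C_0$ on $E$ and $W=0$ elsewhere. Since $\Phi\ell^2\geq\frac{16}{25}\Phi(1)$, identity \eqref{eq:F} yields
\begin{equation}\label{eq:inside}
\frac F{C_0}\leq W-1-\frac Q{800}\qquad\text{on }E .
\end{equation}

\emph{Step 3: properties of $W$.} As $\ell(1)=1$, we have $G=-C_0$ and $W=0$ on $\partial E$. In the variables $x_i/\sqrt{A_i}$, the set $E$ becomes the unit ball, and $w\cdot t$ has mean $\bar wT$ on each centered sphere. The spherical mean of $G$ is therefore
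\[
\bar w\,\Phi\,(d-\lambda T-2\ell T+\ell^2T^2).
\]
This equals $\bar w\sum_i(|\nabla v_i|^2-\lambda v_i^2)$ for the eigenfunctions $v_i(x)=x_i\phi(|x|^2)$ of $\B$, so it has integral zero. Hence $\int_EW=|E|$.

For the lower bound, note that
\[
1-2\ell+\ell^2T=(1-\ell)^2-\ell^2(1-T)\geq-(1-T).
\]
Since $1\leq w_i\leq1+\rho$ and $1+\rho\leq1+\frac d{d+2}\leq\frac{3d}4$, we also have $0\leq w\cdot t\leq\frac{3d}4\bar w$. Consequently, by Lemma~\ref{lem:profile},
\[
G\geq\bar w\,\Phi\Big[\frac d4(1-T)-(\lambda+1-d)T\Big]\geq\frac d4\bar w\,\Phi(1)(1-T)-C_0 .
\]
This proves \eqref{eq:W}.

\emph{Step 4: extension.} Let $\Pi$ be the nearest-point projection onto $E$, and set $U=C_0^{-1/2}\,u\circ\Pi$. This field is bounded and Lipschitz. On $E$, inequality \eqref{eq:pointwise} is \eqref{eq:inside}. Since $\Pi$ is $1$-Lipschitz, at almost every $x\notin E$ the left-hand side of \eqref{eq:pointwise} is at most $F(\Pi x)/C_0$. This is at most $-1$ because $\Pi x\in\partial E$.

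The field $U$ has the required parities, since $\Pi$ commutes with the coordinate reflections. Finally, for $x\notin E$ we have $x_i=(1+s/A_i)(\Pi x)_i$ with some $s>0$, and $s\to\infty$ as $|x|\to\infty$. Using $P_i\geq\frac49$ and $\sum_i(\Pi x)_i^2/A_i=1$, we get $u(\Pi x)\cdot x\geq\frac23\phi(1)\,s$. Thus $U$ is admissible. \qed

\section{The product inequality}\label{sec:product}

For $s\in\R^d$ with mean $\bar s$, write
\[
\Var(s)=\frac1d\sum_i(s_i-\bar s)^2=\frac1{d^2}\sum_{i<j}(s_i-s_j)^2 .
\]

\begin{proposition}\label{prop:main}
Let $k\geq0$. Suppose that $0<m_i\leq\mu_{k+i}$ for $1\leq i\leq d$ and that $\max_im_i\leq R\min_im_i$. Then, with $c_0=1/19200$,
\[
\prod_{i=1}^d\frac{m_i}\lambda\leq4^k\,e^{-c_0\Var(\log m)}.
\]
\end{proposition}

\begin{proof}
Take $U$ and $W$ from Proposition~\ref{prop:trial}, and let $E'=\{T\leq1-\frac1d\}$. On $E'$ we have $W\geq\frac1{10}$ and $Q\leq\frac12\log^25<2$. Hence $W_1=W-\frac Q{800}1_{E'}$ is nonnegative. For $i\neq j$,
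\[
\frac1{|E|}\int_{E'}t_it_j\dd x=\frac{(1-1/d)^{d/2+2}}{(d+2)(d+4)}\geq\frac1{48d^2}.
\]
It follows that $\int W_1\leq|E|\big(1-\frac{c_0}2\Var(\log m)\big)$.

Let $\F$ be the $k$-folding of Lemma~\ref{lem:fold}. By \eqref{eq:orth} and the variational characterization of $\mu_{k+i}$,
\[
\int_\Omega|\nabla(U_i\circ\F)|^2\dd x\geq m_i\int_\Omega(U_i\circ\F)^2\dd x .
\]
Summing over $i$ and using \eqref{eq:pointwise} and \eqref{eq:fold}, we obtain
\begin{equation}\label{eq:mass}
\omega_d\leq\int_\Omega W_1\circ\F\dd x\leq2^k|E|\,e^{-\frac{c_0}2\Var(\log m)}.
\end{equation}
Inserting the value of $|E|$ and squaring completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
Let $4\leq r\leq R$, and let $k$ be the number of indices $1\leq i\leq d$ with $\mu_{n+i}<\mu_{n+d}/r$. Put
\[
m_i=\mu_{n+\min\{k+i,d\}},\qquad \widetilde\mu_i=\max\{\mu_{n+i},\mu_{n+d}/r\}.
\]
Then $m_i\leq\mu_{n+k+i}$ and $\max_im_i\leq r\min_im_i$. Up to order, the list $m$ is obtained from $\widetilde\mu$ by multiplying $k$ entries by $r$. Proposition~\ref{prop:main}, with $n+k$ in place of $k$, therefore gives
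\begin{equation}\label{eq:general}
\prod_{i=1}^d\frac{\widetilde\mu_i}\lambda\leq4^n\Big(\frac4r\Big)^ke^{-c_0\Var(\log m)}.
\end{equation}
Taking $r=4$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
In the preceding proof take $n=0$ and $r=R$. Set $s_i=\log(\widetilde\mu_i/\lambda)$ and $V=\Var(s)$. The relation between the two lists gives
\[
V\leq2\Var(\log m)+\frac{2k}d\log^2R .
\]
By \eqref{eq:general}, we get $d\bar s\leq-2cV$, where
\[
c=\frac12\min\left\{\frac{c_0}2,\frac{\log(R/4)}{\log^2R}\right\}.
\]
Let $p=c/d$. Since $p|s_i-\bar s|\leq p\log R\leq1$, and $e^x\leq1+x+x^2$ for $|x|\leq1$,
\[
\Big(\frac{\mathcal M_p(\Omega)}\lambda\Big)^p\leq\frac1d\sum_ie^{ps_i}\leq e^{p\bar s}(1+p^2V)\leq e^{-p^2V}\leq1 .
\]
Equality throughout forces $V=0$ and $\bar s=0$. Then $\mu_d=\lambda$ and $\max\{\mu_1,\lambda/R\}=\lambda$. Hence $\mu_1=\lambda$, and $\Omega$ is a ball by the Szeg\H{o}--Weinberger theorem. Smaller exponents follow because $\mathcal M_p$ is nondecreasing in $p$.
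\end{proof}

Theorem~\ref{thm:product} consists of the case $p=0$ of Theorem~\ref{thm:power} and the case $n=0$ of Theorem~\ref{thm:shift}.

\section{Stability of the reciprocal sum}\label{sec:stability}

In this section we prove Theorem~\ref{thm:stability} and Corollary~\ref{cor:gap}. Write
\[
y_i=\frac{\mu_i}\lambda,\qquad \delta=\lambda\D,\qquad \Lambda=-\sum_{i=1}^d\log y_i .
\]
Theorem~\ref{thm:product} gives $\Lambda\geq0$ and $y_d\leq4^{1-1/d}$. By the definition of $\psi$,
\begin{equation}\label{eq:decomp}
\delta=\Lambda+\sum_{i=1}^d\psi(y_i),
\end{equation}
which shows that \eqref{eq:product} and \eqref{eq:psi} are equivalent.

\subsection{Displacement of the eigenvalues and of their sum}
Let $M>1$ satisfy $M\geq y_d$. From $\psi'(y)=(y-1)/y^2$ we get
\[
\frac{\psi(y)}{(y-1)^2}=\int_0^1\frac{s\dd s}{(1+s(y-1))^2},
\]
which decreases in $y$. We also get, for $0<y\leq M$,
\[
y-1-\log y=\int_1^ys\psi'(s)\dd s\leq M\psi(y).
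\]
Together with \eqref{eq:decomp}, $\Lambda\geq0$ and $1-y\leq\frac1y-1$, these facts give
\begin{equation}\label{eq:M}
\sum_i(y_i-1)^2\leq\frac{(M-1)^2}{\psi(M)}\,\delta,\qquad -\delta\leq\sum_i(y_i-1)\leq M\delta .
\end{equation}
Since $\psi(4)=\log4-\frac34>\frac35$, the choice $M=4$ proves \eqref{eq:stab1} and \eqref{eq:stab2}.

If $d=2$, then $y_1y_2\leq1$ and $y_2\leq2$. Hence, for $i=1,2$,
\[
\delta=\frac1{y_1}+\frac1{y_2}-2\geq\frac1{y_i}+y_i-2\geq\frac{(y_i-1)^2}2,
\]
and also $\delta\geq y_2+y_1-2\geq-\delta$. These are the stated values of $\gamma_2$ and $\tau_2$.

\subsection{The Fraenkel asymmetry}
We must show that $\A^2\leq64\delta$. Since $\A\leq2$, we may assume $\delta\leq\frac1{16}$. By \eqref{eq:decomp}, we then have $\Lambda\leq\delta$ and $\frac12<y_i<2$ for all $i$.

Apply the proof of Proposition~\ref{prop:main} with $k=0$ and $m_i=\mu_i$. A $0$-folding is an isometry, so after moving $\Omega$, the first inequality in \eqref{eq:mass} implies $\int_\Omega W\geq\omega_d$. As $|E|=\omega_de^{\Lambda/2}$, it follows from \eqref{eq:W} that
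\[
\int_{E\setminus\Omega}W\dd x\leq|E|-\omega_d\leq\frac\Lambda2|E| .
\]
On the other hand, $W\geq\frac15(1-T^{d/2})$ by \eqref{eq:W} and Bernoulli's inequality. Under normalized volume on $E$, the function $T^{d/2}$ is uniformly distributed on $[0,1]$. The integral above is therefore at least $|E\setminus\Omega|^2/(10|E|)$, and so
\[
\frac{|E\setminus\Omega|}{\omega_d}\leq\sqrt{5\Lambda e^\Lambda}\leq\frac73\sqrt\delta .
\]

It remains to compare $E$ with $\B$. Let $q(\theta)=\sum_iy_i\theta_i^2$, and let $\langle\cdot\rangle$ denote the mean over the unit sphere. In polar coordinates,
\[
\frac{|\B\setminus E|}{\omega_d}=\big\langle(1-q^{-d/2})_+\big\rangle\leq\frac d2\big\langle(q-1)^2\big\rangle^{1/2},
\]
while
\[
\big\langle(q-1)^2\big\rangle=\frac{\big(\sum_i(y_i-1)\big)^2+2\sum_i(y_i-1)^2}{d(d+2)} .
\]
We use \eqref{eq:M} with $M=2$ and $1/\psi(2)<5.2$ to obtain
\[
\frac{|\B\setminus E|}{\omega_d}\leq\frac12\sqrt{4\delta^2+10.4\,\delta}\leq\frac53\sqrt\delta .
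\]
Hence $\A\leq2(|\B\setminus E|+|E\setminus\Omega|)/\omega_d\leq8\sqrt\delta$. This proves \eqref{eq:stab3} and completes the proof of Theorem~\ref{thm:stability}.

\subsection{Spectral gaps}
Put $x_*=4^{-(d-j+1)/d}$, $\vartheta=\frac{j-1}{d-j+1}$ and $C_*=\frac{3x_*}{1-x_*}$. Then $C_*$ is the coefficient in \eqref{eq:gap}, and $C_*\geq1$. By \eqref{eq:truncated},
\[
\max\{y_1,y_j/4\}^{j-1}\,y_j^{d-j+1}\leq1,\qquad\text{so}\qquad y_j\leq\min\{y_1^{-\vartheta},4x_*\}.
\]
The convex function $x^{-\vartheta}-x$ agrees with $C_*(1-x)$ at $x=x_*$ and at $x=1$. Hence $y_j-y_1\leq C_*(1-y_1)$ when $x_*\leq y_1\leq1$. When $y_1<x_*$,
\[
y_j-y_1\leq3x_*+(x_*-y_1)\leq C_*(1-x_*)+C_*(x_*-y_1)=C_*(1-y_1).
\]
This proves Corollary~\ref{cor:gap}.

\section{Sharpness of the dependence on the dimension}\label{sec:sharp}

In high dimension, ellipsoids of fixed eccentricity nearly attain equality in \eqref{eq:product}, as the next lemma shows.

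\begin{lemma}\label{lem:ellipsoid}
Let $d\geq7$ and $E=\{\sum_ix_i^2/A_i<1\}$, where $A_1\geq\dots\geq A_d\geq\frac23A_1$. Then
\[
\frac{d+\frac12}{A_i}\leq\mu_i(E)\leq\frac{d+2}{A_i},\qquad 1\leq i\leq d .
\]
\end{lemma}

\begin{proof}
Let $\nu_i$ be the lowest eigenvalue of $E_+=E\cap\{x_i>0\}$ with the Dirichlet condition on $\{x_i=0\}$ and the Neumann condition elsewhere. Its eigenfunction $v_i$ is positive and is even in the other variables. The odd extensions of $v_1,\dots,v_d$ are mutually orthogonal Neumann eigenfunctions of $E$. The trial function $x_i$ gives $\nu_i\leq(d+2)/A_i$.

The function $f=x_i\exp(-|x|^2/(2A_i))$ satisfies
\[
\sum_j\frac{x_j}{A_j}\partial_jf=\frac f{A_i}\Big(1-\sum_j\frac{x_j^2}{A_j}\Big),\qquad -\Delta f=\Big(\frac{d+2}{A_i}-\frac{|x|^2}{A_i^2}\Big)f .
\]
By the first identity, $f$ obeys the same boundary conditions as $v_i$. Since $|x|^2\leq\frac32A_i$ on $E$, Green's formula gives
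\[
\nu_i\int_{E_+}fv_i\dd x=\int_{E_+}(-\Delta f)v_i\dd x\geq\frac{d+\frac12}{A_i}\int_{E_+}fv_i\dd x .
\]

Next, $\mu_{d+1}(\B)\geq2d$. Indeed, modes of angular degree $l\geq2$ have eigenvalue at least $l(l+d-2)$. The nonconstant radial modes and the higher modes of degree one have eigenvalue at least $j_1^2$, which exceeds $2d$ by Lemma~\ref{lem:profile}. A linear change of variables now gives $\mu_{d+1}(E)\geq2d/A_1>(d+2)/A_d$. So $\mu_1(E),\dots,\mu_d(E)$ is the increasing rearrangement of $\nu_1,\dots,\nu_d$. Both bounds are nondecreasing in $i$, so they survive the rearrangement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
In (i), one direction is given by Theorem~\ref{thm:stability} and Corollary~\ref{cor:gap}, so only examples are needed.

For $\tau_d$, take smooth perturbations of $\B$ that are not balls but keep the symmetries of the cube. This group acts irreducibly on the first eigenspace, so $\muu_1=\dots=\muu_d<\lambda$ for small perturbations. Then
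\[
\frac{\D}{|\s-d\lambda|}=\frac1{\lambda\,\muu_1(\Omega)}\longrightarrow\frac1{\lambda^2}.
\]
Thus $\tau_d\leq\lambda^{-2}$ in every dimension; compare \cite[Section 6]{LW26}.

For the other assertions, let $d\to\infty$. Let $E_n$ be the ellipsoid with $A_i=(3/2)^{n/d}$ for $i\leq d-n$ and $A_i=\frac23(3/2)^{n/d}$ for $i>d-n$. It has volume $\omega_d$. By Lemmas~\ref{lem:profile} and \ref{lem:ellipsoid},
\begin{equation}\label{eq:asymp}
y_i=\frac{1+O(1/d)}{A_i}\qquad\text{uniformly in $i$ and $n$}.
\end{equation}

For $E_1$ we have $y_i=1+O(1/d)$ when $i<d$, and $y_d=\frac32+O(1/d)$. Hence
\[
\mathcal D(E_1)=O(1/d),\qquad \mu_d(E_1)-\lambda\sim\frac d2,\qquad \lambda-\mu_1(E_1)=O(1).
\]
So $\gamma_d=O(d^{-3})$, and the coefficient in \eqref{eq:gap} for $j=d$ is at least a constant times $d$.

To bound $\kappa_d$, consider the slab $\{|x_d|<d^{-1/2}\}$, and let $Z$ be a standard normal variable. The fraction of $E_1$ lying in the slab tends to $\mathbb P(|Z|<\sqrt{3/2})$. Among balls of radius $1$, the corresponding fraction is largest for $\B$, where it tends to $\mathbb P(|Z|<1)$. Therefore $\mathcal A(E_1)$ stays bounded away from zero, and $\kappa_d=O(1/d)$. This proves (i).

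Now take $n=\lfloor d/2\rfloor$. By \eqref{eq:asymp}, $\Lambda=O(1)$, whereas $\sum_i\psi(y_i)$ has order $d$. Thus (ii) follows from \eqref{eq:decomp}. The numbers $\log A_i$ are bounded, have mean zero, and have variance bounded away from zero. Hence there are absolute constants $c',C'>0$ such that, for $0<p\leq1$,
\[
\frac{\mathcal M_p(E_n)}\lambda\geq\Big(1-\frac{C'}d\Big)\Big(\frac1d\sum_iA_i^{-p}\Big)^{1/p}\geq\Big(1-\frac{C'}d\Big)(1+c'p^2)^{1/p}\geq\Big(1-\frac{C'}d\Big)(1+c'p).
\]
For $p=2C'/(c'd)$ and large $d$, the right-hand side exceeds $1$. Monotonicity in $p$ gives (iii).
\end{proof}

\end{document}
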